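\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\def\bbZ{\mathbb{Z}}
\def\bbQ{\mathbb{Q}}
\def\bbF{\mathbb{F}}
\def\bbP{\mathbb{P}}
\def\cB{\mathcal{B}}
\def\cF{\mathcal{F}}
\def\cN{\mathcal{N}}
\def\cQ{\mathcal{Q}}
\def\eps{\epsilon}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\pf}{\medskip\noindent\textit{Proof.} }
\newcommand{\done}[1]{\qquad\textbf{QED to #1}\medskip}

\title{The taming of the roots:\\
{\large a power saving for quadratic congruences to prime moduli}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Duke, Friedlander and Iwaniec, and T\'oth, proved that the roots of an irreducible quadratic polynomial modulo primes are equidistributed. Their Type I and Type II estimates stop exactly where a power saving would begin, and the known rates of convergence are logarithmic. We prove that the Weyl sums over primes $p\le x$ are $O(x^{47/48+\eps})$, for either sign of the discriminant. To do so we raise the Type I level from $x^{1/2}$ to $x^{2/3}$, and the top of the Type II range from $x^{1/3}$ to $x^{1/2}$. The starting point is Hooley's method with a level, as used by Gannon to prove positivity in Mathieu Moonshine. The new step is a Burgess-type argument inside SL$_2(\bbZ)$. No spectral theory is needed. We deduce the same saving for Sali\'e sums, and for the Kloosterman sums of Mathieu Moonshine, over prime moduli.
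\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

Let $f\in\bbZ[X]$ be a quadratic polynomial, irreducible over $\bbQ$, with discriminant $D$. It has roots modulo half of the primes, and quadratic reciprocity tells us which half. Where those roots lie is a much harder question. Their positions are measured by the Weyl sums
\begin{equation}\label{weyl}
\rho_h(n)=\sum_{\substack{\nu\bmod n\\ n\mid f(\nu)}}e\left(\frac{h\nu}{n}\right),\qquad e(t)=e^{2\pi i t}\,.
\end{equation}
For fixed $h\ne0$, Hooley \cite{Hoo} proved that $\sum_{n\le x}\rho_h(n)\ll x^{3/4}\log^2x$. Bykovskii \cite{By} and Hejhal \cite{He} lowered the exponent to $2/3+\eps$ using the spectral theory of automorphic forms.

Prime moduli took another decade. Duke, Friedlander \& Iwaniec \cite{DFI} for $D<0$, and T\'oth \cite{To} for $D>0$, proved that $\sum_{p\le x}\rho_h(p)=o(\pi(x))$, so that the fractions $\nu/p$ are equidistributed. The best rate we know of is due to Homma \cite{Hom}: for $D<0$ their discrepancy is $O((\log x)^{-\delta})$ for every $\delta<8/9$ (see also \cite{RSZ}). More recently Ngo \cite{Ngo} sharpened T\'oth's main estimate, within the same range. Grimmelt \& Merikoski \cite{GM} obtained strong uniformity in $D<0$, with error term $o(\pi(x))$. This leaves open the problem of saving a power of $x$, and our main result solves it.

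\head{Theorem A.} \textit{Let $\chi$ be a Dirichlet character and let $\eps>0$. Uniformly for integers $1\le|h|\le x^{1/6}$,
\begin{equation}\label{main}
\sum_{p\le x}\chi(p)\,\rho_h(p)\ll_{f,\chi,\eps}x^{47/48+\eps}\,.
\end{equation}
Hence, uniformly over intervals $I\subseteq[0,1)$,
\begin{equation}\label{discrep}
\#\{(p,\nu)\,:\,p\le x,\ p\mid f(\nu),\ \nu/p\in I\}=|I|\sum_{p\le x}\rho_0(p)+O_{f,\eps}(x^{47/48+\eps})\,.
\end{equation}
The same holds with $p$ restricted on both sides to a fixed arithmetic progression.}\medskip

To see what stood in the way, recall that a sum over primes is built from Type I and Type II sums,
\begin{equation}\label{types}
\sum_{N\le n<2N}\Bigl|\sum_{m\le x/n}\rho_h(mn)\Bigr|\qquad\mathrm{and}\qquad
\sum_{N\le n<2N}\ \sum_{m\le x/n}\alpha_m\beta_n\,\rho_h(mn)\,,
\end{equation}
where $|\alpha_m|,|\beta_n|\le1$. The estimates of \cite{DFI,To,Ngo,GM} treat the first kind up to $N=x^{1/2-\eta}$, and the second up to $N=x^{1/3-\eta}$. This misses the products of two primes near $x^{1/2}$, and the products of three primes near $x^{1/3}$. Such products can be discarded if one only wants $o(\pi(x))$, but they are far too numerous for a power saving. We pass both endpoints by a wide margin.

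\head{Theorem B.} \textit{For each $\eta>0$ there is a $\delta>0$ such that, for each fixed $h\ne0$, the first sum in \eqref{types} is $O(x^{1-\delta})$ when $1\le N\le x^{2/3-\eta}$, and the second is $O(x^{1-\delta})$ when $x^\eta\le N\le x^{1/2-\eta}$.}\medskip

Explicit exponents are given in Theorem 3 below.

Our plan comes from Section 4 of Gannon's proof \cite{Ga} of the weak Mathieu Moonshine conjecture. He needed explicit bounds for series of Kloosterman sums on $\Gamma_0(n)$, and chose to avoid spectral theory. Following Whiteman, he wrote these sums in terms of roots of quadratic congruences. Following Hooley, but carrying the level $n$ along, he parametrised the roots by primitive vectors in finitely many binary quadratic forms. He then summed over one coordinate of the vector using Weil's bound. Section 3 runs this argument in our setting, where it handles small levels. We claim little novelty for that section: estimates of this kind go back to Hooley \cite{Hoo,Hoo2}.

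The new step is in Section 4. In this parametrisation, the summand at level $q$ is essentially $e(k\,\gamma^{-1}(z)/q)$. Here $z$ is a fixed point of the projective line modulo $q$, and $\gamma\in\mathrm{SL}_2(\bbZ)$ acts by M\"obius transformations. A Farey dissection of the plane, of the kind Voronoi \cite{Vo} used for the divisor problem, factors $\gamma$ as a large matrix times a small one. The large factors move $z$ to points which rarely coincide. The sum over the small factors is a function on the projective line, and Weil's bound controls all its moments. The second moment corresponds to the old level $x^{1/2}$, and the higher moments go beyond it.

Combining a count of coincidences with H\"older's inequality and Weil's bound is Burgess' idea \cite{Bu}. Friedlander \& Iwaniec \cite{FI} adapted it to incomplete Kloosterman sums. Their shifts are affine, while ours come from SL$_2(\bbZ)$. M\"obius transformations modulo $q$ have also been used, for bilinear forms in Kloosterman sums, by Shkredov \cite{Sh} and Pascadi \cite{Pa}.

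Reading Gannon's first step backwards, we can return from roots to Kloosterman sums of half-integral weight. For odd primes $p$ put
$$
\mathrm{Sal}(m,n;p)=\sum_{d=1}^{p-1}\left(\frac dp\right)e\left(\frac{m\bar d+nd}{p}\right),\qquad
S(k,p)=\sum_{d=1}^{p-1}e^{-3\pi i\,s(d,p)}\,e\left(\frac{kd}{p}\right),
$$
where $d\bar d\equiv1$ (mod $p$) and $s(d,p)$ is the Dedekind sum. The first is the Sali\'e sum. The second occurs in the Rademacher series for the dimensions of the Mathieu Moonshine representations.

\head{Theorem C.} \textit{Fix integers $m,n$ with $mn$ not a square, and an integer $k\ge1$. Then}
$$
\sum_{2<p\le x}\frac{\mathrm{Sal}(m,n;p)}{\sqrt p}\ll x^{47/48+\eps}\,,\qquad
\sum_{2<p\le x}\frac{S(k,p)}{\sqrt p}\ll x^{47/48+\eps}\,.
$$

The only deep input to these theorems is Weil's bound for exponential sums in one variable. In particular we obtain a proof of the theorems of \cite{DFI,To} which treats both signs of $D$ together and uses no automorphic forms. All implied constants are effective.

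\section{Roots and quadratic forms: Review}

Write $f=f_2X^2+f_1X+f_0$, where we may assume $f_2>0$. The character $\chi$ is fixed, with modulus $d_\chi$. Implied constants may depend on $f$, $\chi$, $\eps$ and an integer $s$ introduced later, and $\eps$ may change from line to line. We write $\tau$ for the divisor function, and $n\sim N$ for $N\le n<2N$. A bar in the numerator of a fraction denotes an inverse modulo the denominator.

Let $\cQ$ be the set of all integral forms $Q=[A,B,C]=AX^2+BXY+CY^2$ of discriminant $D$, primitive or not. Since $D$ is not a square, $AC\ne0$. The group $\Gamma=\mathrm{SL}_2(\bbZ)$ acts by $(Q\circ\gamma)(P)=Q(\gamma P)$, where $P$ is a column vector. For $T=\mat1101$ we have $Q\circ T=[A,B+2A,A+B+C]$. We call the orbits of $\langle T\rangle$ on forms with $A>0$ the \textit{$T$-classes}. For each primitive vector $(u,v)$, fix a matrix $g_{u,v}\in\Gamma$ with that first column.

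We need a way to label the roots of a form modulo a prime. Put
$$
J_Q=\begin{pmatrix}-B&-2C\\2A&B\end{pmatrix}.
$$
This matrix has trace $0$ and determinant $-D$. One checks directly that $J_{Q\circ\gamma}=\gamma^{-1}J_Q\gamma$ and $2Q(P)=\det(P,J_QP)$. So for $p\nmid2D$, the zeros of $Q$ in $\bbP^1(\bbF_p)$ are exactly the eigenlines of $J_Q$. There is one for each square root $\omega$ of $D$ modulo $p$, namely the line $z_\omega(Q)$ with eigenvalue $\omega$.

For squarefree $q$ coprime to $2D$, write $\bbP^1(q)=\prod_{p|q}\bbP^1(\bbF_p)$. When $\omega^2\equiv D$ (mod $q$), define $z_\omega(Q)\in\bbP^1(q)$ prime by prime. Then
\begin{equation}\label{equiv}
z_\omega(Q\circ\gamma)=\gamma^{-1}z_\omega(Q)\,.
\end{equation}
Identify $j\in\bbZ/q\bbZ$ with $(j:1)\in\bbP^1(q)$. Put $e_q(kz)=e(kj/q)$ if $z=(j:1)$, and $e_q(kz)=0$ if some component of $z$ is $\infty$. Finally, define
$$
\rho_h(n;Q)=\sum_{\substack{j\bmod n\\ n\mid Q(j,1)}}e\left(\frac{hj}{n}\right),\qquad
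\Theta_n(Q)=e\left(\frac{hB}{2An}\right)\rho_h(n;Q)\,,
$$
and $\rho_h^*(n)=e\bigl(hf_1/(2f_2n)\bigr)\rho_h(n)$.

\head{Lemma 1(a)} \textit{The sum $\rho_h(n;Q)$ depends on $Q$ only modulo $n$, and $|\rho_h(n;Q)|\le|D|\tau(n)$. Also $\rho_h(n;Q\circ T)=e(-h/n)\rho_h(n;Q)$, so $\Theta_n$ is a function on $T$-classes. If $n=n'n''$ with $n',n''$ coprime and $h/n=h'/n'+h''/n''$, then $\rho_h(n;Q)=\rho_{h'}(n';Q)\rho_{h''}(n'';Q)$.}

\smallskip\noindent\textbf{(b)} \textit{If $q$ is squarefree and coprime to $2D$, then $\rho_k(q;Q)=\sum_\omega e_q(kz_\omega(Q))$, where $\omega$ runs over the square roots of $D$ modulo $q$.}

\smallskip\noindent\textbf{(c)} \textit{For all $m,n\ge1$, coprime or not, $\rho_h^*(mn)=\sum_Q\Theta_n(Q)$, where $Q$ runs over the $T$-classes with $A=f_2m$ and $B\equiv f_1$ (mod $2f_2$).}

\pf In (a), everything but the inequality follows from the definition and the Chinese remainder theorem. For the inequality it suffices to show that $Q(X,1)$ has at most $2p^v$ roots modulo $p^\kappa$, where $v=v_p(D)$. This is clear if $\kappa\le v$. If $\kappa>v$ and there is a root, translate it to $0$. Then $p^\kappa|C$, so $v_p(B)=v/2$, and the congruence reads $p^\kappa|X(AX+B)$. If $v_p(X)>v/2$ then $v_p(AX+B)=v/2$, so $p^{\kappa-v/2}|X$. Otherwise $p^{\kappa-v/2}|AX+B$, which forces $v_p(A)\le v/2$ and determines $X$ modulo $p^{\kappa-v}$. Each case gives at most $p^v$ roots.

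Part (b) is the description of the zeros of $Q$ given above.

For (c), the roots of $f$ modulo $mn$ are the numbers $\mu+mj$, where $\mu$ runs over representatives of the roots of $f$ modulo $m$, and $j$ runs over the roots modulo $n$ of
$$
f(\mu+mX)/m=Q(X,1)\,,\qquad Q=[\,f_2m,\ 2f_2\mu+f_1,\ f(\mu)/m\,]\in\cQ\,.
$$
Replacing $\mu$ by $\mu+m$ replaces $Q$ by $Q\circ T$. Every form with $A=f_2m$ and $B=2f_2\mu+f_1$ arises in this way, because $4f_2f(\mu)=B^2-D=4AC$. Now use $\mu/m=(B-f_1)/(2A)$.\done{Lemma 1}

Taking $Q=[f_2,f_1,f_0]$ in (a) gives $|\rho_h(n)|\le|D|\tau(n)$.

The next lemma is the correspondence between roots and primitive vectors that underlies \cite{Hoo} and Lemma 5 of \cite{Ga}. We remove the automorphs by a decomposition into cones, as in \cite{Za}. After this the sign of $D$ plays no role.

\head{Lemma 2.} \textit{There is a finite list of forms $Q_i\in\cQ$, each positive on the closed first quadrant minus the origin, with the following property. The forms $Q_i\circ g_{u,v}$, for coprime $u\ge1$ and $v\ge0$, represent every $T$-class exactly once.}

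\pf There are finitely many $\Gamma$-orbits in $\cQ$. The $T$-classes in the orbit of a form $Q$ correspond, through $P\mapsto Q\circ g_P$, to the primitive vectors $P$ with $Q(P)>0$, taken modulo the stabiliser of $Q$.

If $D<0$ we may assume $Q$ is positive definite. The stabiliser is then a finite cyclic group of rotations of $Q$. If $D>0$, the set $\{Q>0\}$ consists of two opposite open sectors. The stabiliser is $\pm\langle\sigma\rangle$, where $\sigma$ is hyperbolic and preserves each sector, and the rays between any primitive $P$ in a sector and $\sigma P$ form a fundamental domain. In both cases, then, the stabiliser has a fundamental domain in $\{Q>0\}$ which is a half-open sector with rational edges, and $Q>0$ on both edges. We include its clockwise edge.

Cut this sector along all primitive vectors with $|u|+|v|\le L$, where $L$ is large enough to include the two edges. Consecutive vectors $P,P'$ in anticlockwise order have determinant 1, so the sector is a finite disjoint union of unimodular cones $\{uP+vP':u>0,\,v\ge0\}$. For each cone put the form $Q\circ(P\ P')$ on the list.\done{Lemma 2}

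Each $Q_i$ satisfies $Q_i(u,v)\asymp(u+v)^2$ for real $u,v\ge0$. In particular there are $O(M)$ $T$-classes with $A\le M$. Fix such a list, and put
$$
\Delta=2\,|D|\,f_2\,d_\chi\prod_iQ_i(0,1)\,.
$$

We can now define the sums which carry the whole proof. Let $q,r\ge1$ and $k,l$ be integers, with $q$ squarefree and coprime to $\Delta kr$, and let $\omega^2\equiv D$ (mod $q$). Let $\Phi$ be a function on $\cQ$ which depends only on $Q$ modulo $r$, with $|\Phi|\le1$ and $\Phi(Q\circ T)=e(-l/r)\Phi(Q)$. We call
\begin{equation}\label{harm}
\Psi(Q)=\Phi(Q)\,e_q(kz_\omega(Q))\,e\left(\frac{\xi B}{2A}\right),\qquad\xi=\frac kq+\frac lr\,,
\end{equation}
a \textit{harmonic of type $(q,r,\xi)$}. By \eqref{equiv} it is a function on $T$-classes. Think of $q$ as the level. The modulus $r$ absorbs the awkward primes, and will be small on average. For $M\ge1$ put
$$
W(\Psi;M)=\max_{M'\le M}\Bigl|\sum_{0<A\le M'}\Psi(Q)\Bigr|\,,
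$$
where the sum is over $T$-classes. The trivial bound is $W(\Psi;M)\ll M$.

We quote two standard consequences of Weil's work.

\head{Lemma 3(a)} (\cite{Hoo}; Lemma 6 of \cite{Ga}) \textit{For integers $c\ge1$ and $\kappa$, and any interval $I$ of length $H$,}
$$
\sum_{t\in I,\ \gcd(t,c)=1}e\left(\frac{\kappa\bar t}{c}\right)\ll\left(1+\frac Hc\right)c^{1/2+\eps}\gcd(\kappa,c)^{1/2}\,.
$$
\noindent\textbf{(b)} (see \cite{Bo}) \textit{Let $F\in\bbF_p(z)$ have $n\ge1$ poles on the projective line, all simple. Then $|\sum_ze(F(z)/p)|\le2n\sqrt p$, where $z$ runs over the points of $\bbP^1(\bbF_p)$ which are not poles.}

\section{Sums over forms I: Small level}

In this section we fix one coordinate of the vector $(u,v)$ and sum over the other, as in \cite{Hoo} and Theorem 3 of \cite{Ga}. The point to watch is the dependence on the level.

\head{Theorem 1.} \textit{Let $\Psi$ be a harmonic of type $(q,r,\xi)$, with $0<|\xi|\le M^{1/2}$. Then}
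$$
W(\Psi;M)\ll(qrM)^\eps\,q^{1/2}\,r\,M^{3/4}\,.
$$

\pf By Lemma 2 it suffices to fix one form $Q_0=[A_0,B_0,C_0]$ on the list, and to sum $\Psi(Q_0\circ\gamma)$ over $\gamma=g_{u,v}=\mat u{u'}v{v'}$ with $u\ge1$, $v\ge0$ and $Q_0(u,v)\le M'$. Here $u\ll\sqrt M$, and for each $u$ the variable $v$ lies in an interval of length $O(\sqrt M)$.

For $[A,B,C]=Q_0\circ\gamma$, the relation $uv'-u'v=1$ gives Hooley's identity
$$
\frac B{2A}=\frac{u'}u+\frac{B_0u+2C_0v}{2uA}\,.
$$
The last term is $O(1/(u(u+v)))$. So we may replace $e(\xi B/2A)$ by $e(\xi u'/u)$, at a total cost of $O(|\xi|\log^2(2M))$, which is acceptable.

Now fix $u$. As $q$ is coprime to $C_0$, we can write $z_\omega(Q_0)=(1:y_0)$ with $y_0\in\bbZ$. Put $w=v-uy_0$ and $w'=v'-u'y_0$. Then $uw'-u'w=1$, and $z:=z_\omega(Q_0\circ\gamma)=(w':-w)$. The summand vanishes unless $w$ is coprime to $q$. In that case $z$ is represented by an integer with $wz\equiv-w'$ (mod $q$), so $w(uz+u')\equiv-1$ (mod $qu$). Hence
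\begin{equation}\label{kl1}
e_q(kz)\,e\left(\frac{ku'}{qu}\right)=e\left(\frac{-k\bar w}{qu}\right).
\end{equation}

Write $u=u_1u_2$, where $u_1$ is coprime to $r$ and every prime factor of $u_2$ divides $r$. Since $u'\equiv-\bar w$ (mod $u$), the rest of the summand is
\begin{equation}\label{kl2}
\Phi(Q_0\circ\gamma)\,e\left(\frac{lu'}{ru}\right)
=e\left(\frac{-l\,\overline{ru_2w}}{u_1}\right)\left[\Phi(Q_0\circ\gamma)\,e\left(\frac{lu'\,\overline{u_1}}{ru_2}\right)\right].
\end{equation}
The bracket depends only on $\gamma$ modulo $ru_2$, and is unchanged by $\gamma\mapsto\gamma T$. Two matrices in $\mathrm{SL}_2(\bbZ/ru_2\bbZ)$ with the same first column differ on the right by a power of $T$. So the bracket depends only on $w$ modulo $ru_2$.

Split \eqref{kl1} between the coprime moduli $qu_1$ and $u_2$, and note that $\gcd(u,v)=\gcd(u,w)$. The sum over $v$ becomes
$$
\sum_{w\in I,\ \gcd(w,qu_1)=1}H_u(w)\,e\left(\frac{-\kappa\,\overline{ru_2w}}{qu_1}\right),\qquad\kappa=kr+lq=qr\xi\,.
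$$
Here $I$ is an interval of length $O(\sqrt M)$, and $H_u$ has period $ru_2$ and is bounded by 1. The integer $\kappa$ is nonzero and coprime to $q$.

On each residue class $w=w_0+ru_2t$ we have $w\equiv ru_2(t+t_0)$ (mod $qu_1$) for some integer $t_0$, so Lemma 3(a) applies to the sum over $t$. Adding up the $ru_2$ classes, the sum over $v$ is
$$
\ll\left(ru_2+\frac{\sqrt M}{qu_1}\right)(qu_1)^{1/2+\eps}\gcd(\kappa,u_1)^{1/2}\,.
$$
We have $\sum_{u_1\le U}\gcd(\kappa,u_1)^{1/2}\le\tau(|\kappa|)U$, and $|\kappa|\le qr\sqrt M$. Summing over $u_1\ll\sqrt M/u_2$ therefore gives $O((qrM)^\eps q^{1/2}rM^{3/4}u_2^{-1/2})$. Finally $\sum_{u_2}u_2^{-1/2}\le\prod_{p|r}(1-p^{-1/2})^{-1}\ll r^\eps$.\done{Theorem 1}

\section{Sums over forms II: Large level}

Theorem 1 says nothing once $q>M^{1/2}$, and the spectral estimates stop at $q=M$. In this section we obtain cancellation up to $q=M^{2-\eps}$.

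\head{Theorem 2.} \textit{Let $s\ge2$ be an integer, and let $\Psi$ be a harmonic of type $(q,r,\xi)$ with $|\xi|\le1$. Then}
$$
W(\Psi;M)\ll(qrM)^\eps\left(r^{1/s}M^{1-1/(2s)}q^{(s+1)/(4s^2)}+Mq^{-1/(4s)}\right).
$$

For $r=1$, the first term saves exactly what Burgess' bound \cite{Bu} saves in a character sum of length $\sqrt M$. The proof needs two lemmas. The first shows that the points $z_\omega(Q_0\circ\gamma)$ rarely coincide. It is a lattice point count of the kind found in \cite{SX} and in Section 4 of \cite{GM}.

\head{Lemma 4.} \textit{Let $Q_0$ be a form on the list of Lemma 2, let $q,r,\omega$ be as in \eqref{harm}, and let $L\ge1$. Consider the pairs $\gamma_1,\gamma_2\in\Gamma$, with entries at most $L$ in absolute value, such that
$$
z_\omega(Q_0\circ\gamma_1)=z_\omega(Q_0\circ\gamma_2)\qquad\mathrm{and}\qquad Q_0\circ\gamma_1\equiv Q_0\circ\gamma_2\pmod r\,.
$$
Their number is $O\bigl(L^{2+\eps}(1+L^2/(qr^2))\bigr)$.}

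\pf Write $\|\cdot\|$ for the operator norm, and put $\delta=\gamma_2\gamma_1^{-1}$, so that $\|\delta\|\le4L^2$. Write $Q_0=[A_0,B_0,C_0]$ and $Q=Q_0\circ\delta=[A,B,C]$. By \eqref{equiv} the conditions say that $z_\omega(Q)=z_\omega(Q_0)$ and $Q\equiv Q_0$ (mod $r$). Let
$$
t=-\det(J_Q-J_{Q_0})=(B-B_0)^2-4(A-A_0)(C-C_0)\,.
$$
Clearly $r^2|t$. For each $p|q$ the matrix $J_Q-J_{Q_0}$ annihilates the line $z_\omega(Q_0)$ modulo $p$, so $p|t$. Hence $qr^2|t$.

We first count the possible $\delta$ with $\|\delta\|\le Z$. Since $t\ll Z^2$, there are $O(1+Z^2/(qr^2))$ values of $t$. Because $Q$ and $Q_0$ both have discriminant $D$, the integer $w=A_0B-AB_0$ satisfies $w^2=D(A-A_0)^2+A_0At$. Completing the square,
$$
\bigl(2D(A-A_0)+A_0t\bigr)^2-D(2w)^2=A_0^2\,t\,(t-4D)\,.
$$
For a given $t$ this is a norm equation in $\bbQ(\sqrt D)$, in unknowns of size $O(Z^2)$. If the right side is 0, it has only the zero solution. Otherwise there are $O(Z^\eps)$ ideals of the required norm, each with $O(\log2Z)$ generators of the required size. A solution determines $A$ and $B$, hence $Q$. In turn $Q$ determines $\delta$ up to an automorph of $Q_0$ of norm at most $Z^2$, and there are $O(\log2Z)$ of these. So the number of $\delta$ is
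\begin{equation}\label{deltas}
\ll Z^\eps\left(1+\frac{Z^2}{qr^2}\right).
\end{equation}

Next fix $\delta$, with $\|\delta\|=Z\le4L^2$, and count the $\gamma_1$ with $\|\gamma_1\|,\|\delta\gamma_1\|\le2L$. Write $\delta=\kappa_1\,\mathrm{diag}(Z,Z^{-1})\,\kappa_2$ with rotations $\kappa_1,\kappa_2$. The two rows of $\kappa_2\gamma_1$ then have lengths at most $2L/Z$ and $2L$. So for $\sigma=\mathrm{diag}(Z^{1/2},Z^{-1/2})\kappa_2$ we have $\|\sigma\gamma_1\|\ll L/\sqrt Z$. In the upper half-plane, the hyperbolic distance from $i$ to $gi$ is $2\log\|g\|$. Thus $\gamma_1i$ lies in a hyperbolic disc about $\sigma^{-1}i$ of radius $\log(L^2/Z)+O(1)$. The points of the orbit $\Gamma i$ are uniformly separated, and each comes from four matrices. Comparing areas, there are $O(L^2/Z)$ choices of $\gamma_1$.

Multiply this by \eqref{deltas} and sum over dyadic $Z\ll L^2$.\done{Lemma 4}

The second lemma is the moment estimate. We will need it for thin subsets of a box, so we keep track of the size of the subset.

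\head{Lemma 5.} \textit{Let $K_1,K_2\ge1$ and $G=K_1K_2$. Let $\cB$ be the set of coprime pairs $(c,d)$ with $1\le c\le K_1$ and $0\le d\le K_2$. Let $q,k$ be as in \eqref{harm}. For any $E\subseteq\cB$ and any weights $|w_{c,d}|\le1$,}
$$
\sum_{z\in\bbP^1(q)}\Bigl|\sum_{(c,d)\in E}w_{c,d}\,e_q(k\,g_{c,d}^{-1}z)\Bigr|^{2s}\ll q^\eps\,|E|^s\left(q+q^{1/2}G^s\right).
$$

\pf Expand the power into a sum over $2s$-tuples of vectors $(c_i,d_i)\in E$, and write $g_i=g_{c_i,d_i}$. For each tuple the sum over $z$ factors over the primes $p|q$. The factor at $p$ is
\begin{equation}\label{local}
\sum_ze\left(\frac{k_pF(z)}{p}\right),\qquad F(z)=\sum_{i\le s}g_i^{-1}z-\sum_{i>s}g_i^{-1}z\,,
\end{equation}
where $p\nmid k_p$, and $z$ runs over $\bbP^1(\bbF_p)$ with the points $(c_i:d_i)$ removed. The function $g_i^{-1}z$ has just one pole, which is simple and lies at $(c_i:d_i)$.

There are $O(|E|^s)$ tuples in which every vector occurs at least twice. Each contributes at most $|\bbP^1(q)|\ll q^{1+\eps}$.

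In any other tuple some vector occurs only once, and by symmetry we may suppose it is the first. Distinct vectors of $\cB$ are not proportional, so $\Pi=\prod_{i\ge2}(c_1d_i-c_id_1)$ is nonzero. If $p\nmid\Pi$, the pole of $F$ at $(c_1:d_1)$ cannot cancel, and \eqref{local} is $O(\sqrt p)$ by Lemma 3(b). If $p|\Pi$ we bound \eqref{local} by $p$. So the tuple contributes $O(q^{1/2+\eps}\gcd(q,\Pi)^{1/2})$. By Cauchy--Schwarz, all such tuples together contribute
\begin{equation}\label{offdiag}
\ll q^{1/2+\eps}|E|^s\Biggl(\sum_{(c_1,d_1)\in\cB}\Bigl(\sum_{\substack{(c,d)\in\cB\\(c,d)\ne(c_1,d_1)}}\gcd(q,c_1d-cd_1)\Bigr)^{2s-1}\Biggr)^{1/2}.
\end{equation}

For $n|q$, the vectors $(c,d)\in\bbZ^2$ with $n|c_1d-cd_1$ form a lattice of index $n$ containing $(c_1,d_1)$. If this lattice contains another vector of $\cB$, then its points in the rectangle $[0,K_1]\times[0,K_2]$ are not collinear. Pick's theorem, applied to their convex hull, then shows that there are $O(G/n)$ of them. Hence the innermost sum in \eqref{offdiag} is $O(\tau(q)G)$, and \eqref{offdiag} is $O(q^{1/2+\eps}|E|^sG^s)$.\done{Lemma 5}

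\noindent\textit{Proof of Theorem 2.} The claimed bound increases with $M$, so it suffices to treat $M'=M$. By Lemma 2 we may fix one form $Q_0$ on the list, and estimate
$$
S=\sum_{\substack{u\ge1,\ v\ge0,\ \gcd(u,v)=1\\Q_0(u,v)\le M}}\Psi(Q_0\circ g_{u,v})\,.
$$
Put
$$
K=q^{1/(4s)}\,,\qquad L=\sqrt M/K\,.
$$
We may assume that $K$ exceeds a large constant and that $M\ge q^{(s+1)/(2s)}$, since otherwise the trivial bound is enough. In particular $L\ge K$.

\smallskip\noindent\textit{Step 1: Dissection.} List the primitive vectors with $u,v\ge0$ and $u+v\le L$ in anticlockwise order. Under $(u,v)\mapsto v/(u+v)$ they become the Farey fractions of order $\lfloor L\rfloor$. Let $\cF$ be the set of matrices $\gamma=(P_1\ P_2)$ whose columns are consecutive in this list, and write $\ell_1,\ell_2$ for the coordinate sums of $P_1,P_2$. By the basic properties of Farey fractions, $\gamma\in\Gamma$, the pair $(\ell_1,\ell_2)$ determines $\gamma$, and
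\begin{equation}\label{farey}
\ell_1,\ell_2\le L<\ell_1+\ell_2\,.
\end{equation}
Each primitive vector with $u\ge1$ and $v\ge0$ is uniquely $cP_1+dP_2$, with $\gamma\in\cF$ and with coprime $c\ge1$, $d\ge0$.

Write $Q_\gamma=Q_0\circ\gamma=[A_\gamma,B_\gamma,C_\gamma]$. Its coefficients are $O(L^2)$, and
\begin{equation}\label{size}
Q_\gamma(c,d)\asymp(c\ell_1+d\ell_2)^2\qquad\mathrm{for\ real}\ c,d\ge0\,.
\end{equation}
Let $V(\gamma)$ be the set of integer pairs $c\ge1$, $d\ge0$ with $Q_\gamma(c,d)\le M$. Since $\Psi$ is a function on $T$-classes,
$$
S=\sum_{\gamma\in\cF}\ \sum_{\substack{(c,d)\in V(\gamma)\\ \gcd(c,d)=1}}\Psi(Q_\gamma\circ g_{c,d})\,.
$$
We would like the inner sum to depend on $\gamma$ only through $z_\omega(Q_\gamma)$ and $Q_\gamma$ modulo $r$. Two things prevent this: the factor $e(\xi B/2A)$, and the region $V(\gamma)$.

\smallskip\noindent\textit{Step 2: The real phase.} Let $g_{c,d}=\mat c{c'}d{d'}$ and $[A,B,C]=Q_\gamma\circ g_{c,d}$. With $Y_1=2A_\gamma c+B_\gamma d$ and $Y_2=B_\gamma c+2C_\gamma d$, we have $2A=cY_1+dY_2$ and $B=c'Y_1+d'Y_2$. Therefore
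$$
\frac B{2A}-\frac{c'+d'}{c+d}=\frac{Y_2-Y_1}{2A(c+d)}\ll\frac{L^2}A\,.
$$
The sum of $L^2/A$ over all terms of $S$ is $O(L^2\log M)$. So if we define
$$
\psi(z,Q;E)=\sum_{\substack{(c,d)\in E\\ \gcd(c,d)=1}}\Phi(Q\circ g_{c,d})\,e\left(\xi\,\frac{c'+d'}{c+d}\right)e_q(k\,g_{c,d}^{-1}z)\,,
$$
then \eqref{equiv} and $|\xi|\le1$ give
\begin{equation}\label{Spsi}
S=\sum_{\gamma\in\cF}\psi\bigl(z_\omega(Q_\gamma),Q_\gamma;V(\gamma)\bigr)+O(MK^{-2}\log M)\,.
\end{equation}
The function $\psi$ depends on $Q$ only modulo $r$.

\smallskip\noindent\textit{Step 3: The region.} We show that $V(\gamma)$ is nearly a triangle, and then build that triangle from a small stock of strips. This is the usual chaining device from the theory of maximal inequalities.

By \eqref{farey} and \eqref{size}, $A_\gamma C_\gamma\gg L^2$. Also $B_\gamma^2=4A_\gamma C_\gamma+D$. If $B_\gamma$ were negative we would get $Q_\gamma(\sqrt{C_\gamma},\sqrt{A_\gamma})=O(1)$, contradicting \eqref{size} because $L$ is large. So $B_\gamma=2\sqrt{A_\gamma C_\gamma}\,(1+O(L^{-2}))$. With $a=\sqrt{A_\gamma/M}$ and $b=\sqrt{C_\gamma/M}$, this gives
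\begin{equation}\label{triangle}
Q_\gamma(c,d)=M(ac+bd)^2\,(1+O(L^{-2}))\qquad\mathrm{for}\ c,d\ge0\,.
\end{equation}

Let $K_1,K_2$ be the powers of 2 with $1\le K_1a<2$ and $1\le K_2b<2$. Then $K_i\asymp KL/\ell_i\gg K$, and in particular $K_i\ge1$. Only $O(\log^2M)$ pairs $(K_1,K_2)$ occur. Fix one, let $\cF'$ be the corresponding subset of $\cF$, and write
$$
G=K_1K_2=K^2\lambda\,,\qquad\lambda\gg1\,.
$$
For $\gamma\in\cF'$ we have $\max(\ell_1,\ell_2)\asymp L$, and so $\min(\ell_1,\ell_2)\asymp L/\lambda$. By \eqref{farey}, a given value $\ell$ of the minimum allows at most $2\ell$ pairs $(\ell_1,\ell_2)$. Hence
\begin{equation}\label{count}
|\cF'|\ll L^2/\lambda^2\,.
\end{equation}

For $j\ge0$, round $a$ and $b$ down to multiples $a_j$ of $2^{-j}/K_1$ and $b_j$ of $2^{-j}/K_2$. Let $V_j$ be the set of integer pairs $c\ge1$, $d\ge0$ with $a_jc+b_jd\le1$. Then $V_0\supseteq V_1\supseteq\cdots$, and $V_0$ lies in the box $c\le K_1$, $d\le K_2$. Put $E_0(\gamma)=V_0$, and $E_j(\gamma)=V_{j-1}\setminus V_j$ for $j\ge1$. Choose $j_0$ with $K\le2^{j_0}<2K$.

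For $K^{-1}\ll\theta\le1$, a strip $ac+bd=1+O(\theta)$ contains $O(\theta G)$ integer points with $c,d\ge0$. Indeed there are $O(K_2)$ values of $d$, and each allows $O(1+\theta K_1)=O(\theta K_1)$ values of $c$. For $1\le j\le j_0$ the set $E_j(\gamma)$ lies in such a strip with $\theta=2^{-j}$. Moreover it is determined by $(a_j,b_j)$. So for $0\le j\le j_0$,
\begin{equation}\label{strips}
|E_j(\gamma)|\ll2^{-j}G\,,\qquad\#\{E_j(\gamma):\gamma\in\cF'\}\le4^j\,.
\end{equation}

By \eqref{triangle}, the symmetric difference of $V(\gamma)$ and $V_{j_0}$ lies in a strip with $\theta=1/K$. Replacing $V(\gamma)$ by $V_{j_0}$ for all $\gamma\in\cF'$ therefore costs $O(|\cF'|G/K)=O(M/K)$. Since $V_{j_0}$ is $E_0$ with the disjoint sets $E_1,\ldots,E_{j_0}$ removed, the contribution of $\cF'$ to \eqref{Spsi} is
\begin{equation}\label{chain}
\ll\frac MK+\sum_{j=0}^{j_0}S_j\,,\qquad S_j=\sum_{\gamma\in\cF'}\bigl|\psi\bigl(z_\omega(Q_\gamma),Q_\gamma;E_j(\gamma)\bigr)\bigr|\,.
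\end{equation}

\smallskip\noindent\textit{Step 4: H\"older's inequality.} Let $R$ run over the residue classes of forms in $\cQ$ modulo $r$. Given $A$ and $B$ modulo $r$, there are at most $\gcd(4A,r)$ choices of $C$. So there are at most $4r^2\tau(r)$ classes $R$.

Let $\cN(z,R)$ be the number of $\gamma\in\cF'$ with $z_\omega(Q_\gamma)=z$ and $Q_\gamma\in R$. Then
$$
S_j\le\sum_{z,R}\cN(z,R)\max_E|\psi(z,R;E)|\,,
$$
where $E$ runs over the at most $4^j$ sets in \eqref{strips}. By H\"older's inequality,
$$
S_j^{2s}\le\Bigl(\sum_{z,R}\cN(z,R)\Bigr)^{2s-2}\Bigl(\sum_{z,R}\cN(z,R)^2\Bigr)\sum_R\sum_E\sum_{z\in\bbP^1(q)}|\psi(z,R;E)|^{2s}\,.
$$
We bound the first factor by \eqref{count}, the second by Lemma 4, and the sum over $z$ in the third by Lemma 5. In Lemma 5 the term $q^{1/2}G^s$ dominates, because $G^s\gg K^{2s}=q^{1/2}$. Up to a factor $(qrM)^\eps$, we obtain
\begin{align*}
S_j^{2s}&\ll\left(\frac{L^2}{\lambda^2}\right)^{2s-2}L^2\left(1+\frac{L^2}{qr^2}\right)r^2\,4^j\,(2^{-j}G)^s\,q^{1/2}G^s\\
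&=(KL)^{4s}\,\lambda^{4-2s}\,2^{(2-s)j}\left(\frac{r^2q^{1/2}}{L^2}+q^{-1/2}\right).
\end{align*}
As $s\ge2$, the powers of $\lambda$ and of 2 are bounded. Also $(KL)^2=M$ and $L^2=Mq^{-1/(2s)}$. So
$$
S_j\ll(qrM)^\eps M\left(\frac{r^2q^{(s+1)/(2s)}}{M}+q^{-1/2}\right)^{1/(2s)}.
$$
Insert this into \eqref{chain}, note that $M/K=Mq^{-1/(4s)}$, and sum over the pairs $(K_1,K_2)$.\done{Theorem 2}

\section{What happens at the primes?}

In this section we turn Theorems 1 and 2 into Type I and Type II estimates, and then prove Theorems A, B and C. For $1\le N\le x$ and $|\alpha_m|,|\beta_n|\le1$, define
\begin{align*}
\Sigma_{\rm I}&=\sum_{n\sim N}\max_{y\le x}\Bigl|\sum_{m\le y/n}\chi(m)\rho_h(mn)\Bigr|\,,\\
\Sigma_{\rm II}&=\max_{y\le x}\Bigl|\sum_{n\sim N}\ \sum_{m\le y/n}\alpha_m\beta_n\,\rho_h(mn)\Bigr|\,.
\end{align*}
To treat both theorems at once, put
$$
\eta_1(n,M)=\frac{n^{1/2}}{M^{1/4}}\,,\qquad
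\eta_s(n,M)=n^{-1/(4s)}+\left(\frac{n^{(s+1)/(2s)}}{M}\right)^{1/(2s)}\quad(s\ge2)\,.
$$

\head{Theorem 3.} \textit{Let $M=x/N$. Suppose either that $s=1$ and $1\le|h|\le M^{1/2}$, or that $s\ge2$ and $1\le|h|\le N$. Then}
$$
\Sigma_{\rm I}\ll x^{1+\eps}\,\eta_s(N,M)\,,\qquad
\Sigma_{\rm II}\ll x^{1+\eps}\left(N^{-1}+\eta_s(N^2,M)\right)^{1/2}.
$$

\pf We have $\rho_h(n)-\rho_h^*(n)\ll|h|\tau(n)/n$. So replacing $\rho_h$ by $\rho_h^*$ changes either sum by $O(|h|x^\eps)=O(x^{1+\eps}M^{-1/4})$, which is acceptable.

Let $q(n)$ be the product of the primes which divide $n$ exactly once and do not divide $\Delta h$, and let $r(n)=n/q(n)$. Then $r(n)$ is a divisor of $\Delta h$ times a powerful number, and every powerful number has the form $a^2b^3$. Hence for $Y\le4x^2$,
\begin{equation}\label{ravg}
\sum_{n\le Y}r(n)^{1/2}\le Y\sum_{d|\Delta h}\ \sum_{a,b\le Y}(da^2b^3)^{-1/2}\ll Yx^\eps\,.
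\end{equation}
Suppose $n\le4x^2$, and $\Psi$ is a harmonic of type $(q(n),r,\xi)$ with $r\ll r(n)$ and $0<|\xi|\le|h|/N$. Then Theorem 1 (if $s=1$) or Theorem 2 (if $s\ge2$) gives
\begin{equation}\label{unified}
W(\Psi;f_2M)\ll x^\eps\,r(n)^{1/2}\,M\,\eta_s(n,M)\,.
\end{equation}

Consider first $\Sigma_{\rm I}$. Put $\tilde\chi(Q)=\chi(A/f_2)$ if $f_2|A$ and $B\equiv f_1$ (mod $2f_2$), and $\tilde\chi(Q)=0$ otherwise. This is invariant under $T$, and depends only on $Q$ modulo $2f_2d_\chi$. By Lemma 1(c), the sum over $m$ equals the sum of $\tilde\chi(Q)\Theta_n(Q)$ over the $T$-classes with $A\le f_2y/n$. Write $q=q(n)$ and $h/n=k/q+l/r(n)$ with integers $k,l$. Then $k$ is coprime to $q$, because $h$ is. By Lemma 1(a),(b),
$$
\tilde\chi(Q)\Theta_n(Q)=\sum_\omega\tilde\chi(Q)\,\rho_l(r(n);Q)\;e_q(kz_\omega(Q))\;e\left(\frac hn\cdot\frac B{2A}\right).
$$
There are at most $\tau(n)$ terms. Each is $|D|\tau(n)$ times a harmonic of type $(q(n),\,2f_2d_\chi r(n),\,h/n)$. So the bound for $\Sigma_{\rm I}$ follows from \eqref{unified} and \eqref{ravg}.

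Now consider $\Sigma_{\rm II}$. We may take $y\in\frac12+\bbZ$. Perron's formula on the line $\mathrm{Re}\,w=1/\log2x$, truncated at height $x^2$, replaces the condition $mn\le y$ by $m\le M$. This costs a factor $O(\log2x)$ and an error $O(x^\eps)$, and multiplies $\alpha_m,\beta_n$ by $m^{-w},n^{-w}$. By Lemma 1(c) and Cauchy--Schwarz,
\begin{align}
\Bigl|\sum_{m\le M}\sum_{n\sim N}\alpha_m\beta_n\rho_h^*(mn)\Bigr|^2
&\ll M\sum_{0<A\le f_2M}\Bigl|\sum_{n\sim N}\beta_n\Theta_n(Q)\Bigr|^2\nonumber\\
&\le M\sum_{n_1,n_2\sim N}\Bigl|\sum_{0<A\le f_2M}\Theta_{n_1}(Q)\overline{\Theta_{n_2}(Q)}\Bigr|\,,\label{cauchy}
\end{align}
where by positivity we have extended the sum to all $T$-classes in the range. The terms $n_1=n_2$ contribute $O(x^\eps M^2N)$.

Let $n_1\ne n_2$, and put $n=n_1n_2$ and $q=q(n)$. Write $n_i=q_ir_i$ with $q_i=\gcd(q,n_i)$. Then $q=q_1q_2$ and $r(n)=r_1r_2$, and $q_1$, $q_2$, $r_1r_2$ are pairwise coprime. Write $h/n_i=k_i/q_i+l_i/r_i$, and let $k=k_1q_2-k_2q_1$, which is coprime to $q$. By Lemma 1(a),
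$$
\Theta_{n_1}(Q)\overline{\Theta_{n_2}(Q)}=\rho_{l_1}(r_1;Q)\,\overline{\rho_{l_2}(r_2;Q)}\;\rho_k(q;Q)\;e\left(\frac{\xi B}{2A}\right),
$$
where
$$
\xi=\frac h{n_1}-\frac h{n_2}=\frac kq+\frac{l_1r_2-l_2r_1}{r(n)}\,,\qquad0<|\xi|\le\frac{|h|}N\,.
$$
By Lemma 1(b), this is a combination of $O(x^\eps)$ harmonics of type $(q(n),r(n),\xi)$, with coefficients $O(x^\eps)$. Each $n\in[N^2,4N^2)$ comes from at most $\tau(n)$ pairs $(n_1,n_2)$. So by \eqref{unified} and \eqref{ravg}, the terms $n_1\ne n_2$ contribute $O(x^\eps M^2N^2\eta_s(N^2,M))$ to \eqref{cauchy}.\done{Theorem 3}

For $1\le|h|\le x^{1/6}$ we may use $s=1$ when $N\le x^{1/6}$, and any $s\ge2$ when $N\ge x^{1/6}$. Table 1 records what $s=1$ and $s=2$ give.

\begin{center}
{\bf Table 1.} Bounds for $\Sigma/x^{1+\eps}$ when $1\le|h|\le x^{1/6}$

\medskip
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{c|c|c|c|c}
Sum&range of $N$&$s$&bound from Theorem 3&worst case\\ \hline
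$\Sigma_{\rm I}$&$1\le N\le x^{1/6}$&1&$N^{3/4}x^{-1/4}$&$x^{-1/8}$\\
$\Sigma_{\rm I}$&$x^{1/6}\le N\ll x^{11/21}$&2&$N^{-1/8}+N^{7/16}x^{-1/4}$&$x^{-1/48}$\\ \hline
$\Sigma_{\rm II}$&$x^{1/24}\le N\le x^{1/6}$&1&$N^{-1/2}+N^{5/8}x^{-1/8}$&$x^{-1/48}$\\
$\Sigma_{\rm II}$&$x^{1/6}\le N\ll x^{1/3}$&2&$N^{-1/8}+N^{5/16}x^{-1/8}$&$x^{-1/48}$
\end{tabular}
\end{center}

\medskip\noindent\textit{Proof of Theorem B.} For $N\le x^{1/6}$ use $s=1$. This gives $\Sigma_{\rm I}\ll x^{7/8+\eps}$ and $\Sigma_{\rm II}\ll x^{1+\eps}(N^{-1/2}+x^{-1/48})$. For $N\ge x^{1/6}$ fix an integer $s\ge\max(2,1/\eta)$. If $N\le x^{2/3-\eta}$, then
$$
N^{(s+1)/(2s)}/M=N^{3/2+1/(2s)}/x\le x^{-\eta}\,.
$$
If $N\le x^{1/2-\eta}$, then
$$
N^{(s+1)/s}/M=N^{2+1/s}/x\le x^{-\eta}\,.
$$
So in both cases Theorem 3 saves a fixed power of $x$.\done{Theorem B}

\noindent\textit{Proof of Theorem A.} Higher prime powers contribute $O(x^{1/2+\eps})$. So by partial summation, \eqref{main} will follow from
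\begin{equation}\label{lambda}
\sum_{n\le y}\Lambda(n)\chi(n)\rho_h(n)\ll x^{47/48+\eps}\qquad\mathrm{for\ all}\ y\le x\,.
\end{equation}
Heath-Brown's identity \cite{HB} states that for $n\le x$,
$$
\Lambda(n)=\sum_{j=1}^3(-1)^{j-1}\binom3j\sum_{\substack{m_1\cdots m_jn_1\cdots n_j=n\\m_1,\ldots,m_j\le x^{1/3}}}\mu(m_1)\cdots\mu(m_j)\log n_1\,.
$$
Insert this, and restrict each of the at most six variables to a dyadic range $[x^{\sigma_i},2x^{\sigma_i})$ with $\sigma_i\ge0$. There are $O(\log^6x)$ nonempty blocks, and in each of them $\sum_i\sigma_i\le1$.

Suppose some subsum of the $\sigma_i$ lies in $[\frac1{24},\frac13]$. Let $n$ be the product of the corresponding variables, and $m$ the product of the others. The block is then $O(1)$ sums of Type II with coefficients $O(x^\eps)$. By Table 1 it is $O(x^{47/48+\eps})$.

Otherwise each $\sigma_i$ is either small ($<\frac1{24}$) or large ($>\frac13$). The small ones have total $\sigma<\frac1{24}$, since adding them one at a time cannot jump over the interval $[\frac1{24},\frac13]$. If none is large, the block is trivially $O(x^{1/24+\eps})$. If not, there are one or two large variables. They are among the $n_i$, because $m_i\le x^{1/3}$. Let $m$ be a variable with the largest exponent, and let $n$ be the product of all the others. The exponents of those others add up to at most
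$$
\sigma+\frac{1-\sigma}2<\frac{25}{48}<\frac{11}{21}\,.
$$
The weight on $m$ is $\chi(m)$ or $\chi(m)\log m$, and partial summation removes the logarithm. So the block is bounded by $x^\eps$ times $O(1)$ sums of Type I. By Table 1 it is again $O(x^{47/48+\eps})$. This proves \eqref{lambda}.

Finally, by the Erd\H os--Tur\'an inequality the error in \eqref{discrep} is
$$
\ll\frac xH+\sum_{1\le h\le H}\frac1h\Bigl|\sum_{p\le x}\rho_h(p)\Bigr|
$$
for any $H\ge1$. Take $H=x^{1/48}$ and apply \eqref{main}. A fixed progression is detected by the characters $\chi$.\done{Theorem A}

\noindent\textit{Proof of Theorem C.} Sali\'e's evaluation (Lemma 12.4 of \cite{IK}) says that for $p\nmid2mn$,
$$
\mathrm{Sal}(m,n;p)=\varepsilon_p\left(\frac np\right)\sqrt p\ \rho_2(p)\qquad\mathrm{with}\ f=X^2-mn\,,
$$
where $\varepsilon_p$ is $1$ or $i$ according as $p\equiv1$ or $3$ (mod 4). On these primes $\varepsilon_p(\frac np)$ is a linear combination of characters modulo $4|n|$, so \eqref{main} applies.

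For the second sum we use Lemma 4 of \cite{Ga} at level 1, in the form displayed at the start of its proof:
$$
S(k,p)=\frac{-i\sqrt p}2\sum_{\substack{t\bmod4p\\t^2\equiv1-8k\ (\mathrm{mod}\ 8p)}}(-1)^{(t-1)/2}\,e\left(\frac t{4p}\right).
$$
Pair $t=4\nu+1$ with $-t$. The congruence becomes $p\mid2\nu^2+\nu+k$, and so $S(k,p)=\sqrt p\ \mathrm{Im}\,\rho_1^*(p)$ for $f=2X^2+X+k$. This $f$ has discriminant $1-8k<0$. Since $\rho_1^*(p)=\rho_1(p)+O(1/p)$, \eqref{main} applies again.\done{Theorem C}

\section{Speculations}

We end with some questions that this paper does not answer.

One expects \eqref{main} to hold with exponent $1/2+\eps$, and we are far from that. The value $47/48$ is forced in our argument by the products of three factors near $x^{1/3}$. We treat these as Type II sums, although in the critical case all three variables have smooth weights. It would be interesting to make use of this. The other worst cases in Table 1 would then have to be improved as well.

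The limit $q<M^{2-\eps}$ in Theorem 2 is the counterpart of Burgess' exponent $1/4$. It comes from the term $q^{1/2}$ in Lemma 5, so to pass it by this method one would need cancellation between different complete sums.

We have kept $f$ fixed. Gannon's bounds \cite{Ga} are explicit in the discriminant, and those of \cite{GM} allow it to be very large. A uniform version of Theorem 2 should presumably count the coincidences of Lemma 4 over all classes of forms at once.

Type I and Type II estimates for these roots also govern the greatest prime factor of $n^2+1$ \cite{Hoo2,GM}. That problem needs large savings, whereas in the new ranges ours are small. We have not worked out what improvement, if any, they give there.

Finally, the substitution behind Lemma 1(c) makes sense for polynomials of any degree. What is special to degree 2 is Lemma 2: the polynomials $f(\mu+mX)/m$ fill out, up to a congruence condition, finitely many orbits of a group which acts on their roots. We know no substitute for this in higher degree.

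\end{document}
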